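\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Local maxima of Laplace eigenvalues on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all local maximizers of all normalized Laplace eigenvalues on the two-sphere. The $k$-th eigenvalue has a local maximizer if and only if $k$ is a perfect square. For $k=m^2$, the local maximizers are the metrics induced by the linearly full minimal spheres of least area in $\Sph^{2m}$, and the local maximum equals $4\pi m(m+1)$. The proof uses a transformation of Moutard type that preserves the index, the nullity and the total mass of a Schr\"odinger potential.
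\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $g$ be a smooth metric on a closed surface $\Sigma$, and let
\[
0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots
\]
be the eigenvalues of $\Delta_g=-\operatorname{div}_g\operatorname{grad}_g$. We study the functionals
\[
\overline\lambda_k(g)=\lambda_k(g)\operatorname{Area}_g(\Sigma).
\]
Their critical points in a conformal class come from harmonic maps to spheres \cite{Nad96,ESI08}. This link underlies the existence theory for maximizers, which Vinokurov \cite{Vin25} simplified and extended to metrics with symmetries.

On $\Sph^2$, the supremum of $\overline\lambda_k$ is $8\pi k$ \cite{Her70,KNPP21}. It is attained only for $k=1$. On the other hand, there are many critical points, since every harmonic map $\Sph^2\to\Sph^n$ gives one. Some of them become maximizers when a symmetry is imposed. For example, the round metric maximizes $\overline\lambda_1,\dots,\overline\lambda_{11}$ among icosahedrally invariant metrics \cite{Vin25}.

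This raises the question of which critical points are local maxima when no symmetry is imposed. Second variation formulas for eigenvalue functionals were derived recently by Karpukhin \cite{Kar25} and Narita \cite{Nar26}, and the behavior of $\overline\lambda_1$ near its maximizers was studied in \cite{KNPS21}. In the present paper, we answer the question on $\Sph^2$ for every $k$.

\subsection{Classification of the local maximizers}

By results of Calabi and Barbosa, a linearly full minimal sphere in $\Sph^{2m}$ has area at least $2\pi m(m+1)$. Those of least area form one orbit of $SO(2m+1,\C)$, which contains the Veronese immersion by spherical harmonics of degree $m$; see Proposition~\ref{prop:CB}.

\begin{definition}
A metric on $\Sph^2$ is of \emph{Veronese type of order $m$} if, up to a constant factor, it is induced by a linearly full minimal immersion $\Sph^2\to\Sph^{2m}$ of area $2\pi m(m+1)$.
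\end{definition}

Round metrics are of Veronese type of every order. In a fixed conformal class, the unit area metrics of order $m$ depend on $m(2m+1)$ real parameters. Only three of these come from conformal automorphisms.

\begin{theorem}\label{thm:main}
Let $g$ be a smooth metric on $\Sph^2$ and $k\ge1$. The following are equivalent.
\begin{enumerate}
\item $g$ is a local maximizer of $\overline\lambda_k$ in $[g]$ for the $C^\infty$ topology.
\item $g$ is a local maximizer of $\overline\lambda_k$ in $[g]$ for the $C^0$ topology.
\item $k=m^2$, and $g$ is of Veronese type of order $m$.
\end{enumerate}
In this case, $\overline\lambda_k(g)=4\pi m(m+1)$ and $\lambda_k(g)$ has multiplicity $2m+1$.
\end{theorem}

\begin{remark}
A suitably normalized uniformizing diffeomorphism depends continuously on the metric in the $C^\infty$ topology. So condition (1) is the same as local maximality among all smooth metrics on $\Sph^2$.
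\end{remark}

We obtain Theorem~\ref{thm:main} from a statement on potentials of arbitrary sign. From now on, $\Delta$, norms and integrals refer to the unit round metric $g_{\Sph^2}$. For $V\in C^\infty(\Sph^2)$, put $L_V=\Delta-V$. Let $\ind V$ be the number of its negative eigenvalues and $\nul V=\dim\ker L_V$. We call $V$ \emph{locally $k$-maximal} if $\ind V\le k$ and
\[
\int\tilde V\le\int V\qquad\text{for all smooth $\tilde V$ near $V$ with }\ind\tilde V\le k .
\]
Let $\mathcal V_m$ be the set of densities $|d\Phi|^2$ of linearly full harmonic maps $\Phi\colon\Sph^2\to\Sph^{2m}$ with $\int|d\Phi|^2=4\pi m(m+1)$.

\begin{theorem}\label{thm:pot}
Let $k\ge1$. If $V$ is locally $k$-maximal for the $C^\infty$ topology, then $k=m^2$ and $V\in\mathcal V_m$. This remains true if one only allows competitors $\tilde V$ that agree with $V$ near a given finite set.

Conversely, every $V\in\mathcal V_m$ has $\ind V=m^2$ and $\nul V=2m+1$, and is locally $m^2$-maximal for the $C^0$ topology.
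\end{theorem}

\subsection{Applications}

\begin{corollary}
If $k$ is not a perfect square, then at every smooth metric on $\Sph^2$ one can strictly increase $\overline\lambda_k$ by a conformal change that is arbitrarily small in $C^\infty$.
\end{corollary}

\begin{corollary}
For each $m\ge1$, all metrics $g\in[g_{\Sph^2}]$ in some $C^0$-neighborhood of $g_{\Sph^2}$ satisfy
\[
\overline\lambda_{m^2}(g)\le4\pi m(m+1),
\]
with equality exactly for the metrics of Veronese type of order $m$.
\end{corollary}

For the equality case, note that a nearby metric with the same value is again a local maximizer. When $m\ge2$, these local maxima lie strictly below the supremum $8\pi m^2$. In the icosahedral example above, the symmetry is therefore unnecessary near the round metric for $k\in\{1,4,9\}$, and it is essential for the other eight values of $k$.

\begin{remark}
Theorem~\ref{thm:pot} also recovers the known value $8\pi k$ of the supremum without index estimates for harmonic spheres. Take the least $k$ for which the supremum exceeds $8\pi k$. By the existence theorem (see \cite{Vin25}, with the trivial group), it is attained on a density $|d\Phi|^2$ with finitely many zeros. This density is locally $k$-maximal under perturbations supported away from its zeros. So the supremum is $4\pi m(m+1)\le8\pi m^2=8\pi k$, a contradiction.
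\end{remark}

\begin{remark}
Our results are confined to the sphere. The main global question in positive genus is the conjecture of Kao, Lai and Osting \cite{KLO17} that $\sup\overline\lambda_k=8\pi^2/\sqrt3+8\pi(k-1)$ on the torus; see \cite{Nad96} for $k=1$ and \cite{Pig26} for $k=2$. We do not settle it. In positive genus the closed forms used below have periods, and the transformation need not preserve the index.
\end{remark}

\subsection{Ideas of the proof}

\begin{enumerate}
\item Two solutions $f,h$ of $L_Vu=0$ define a function $\beta$ by $d\beta=*(f\,dh-h\,df)$, and new potentials $V-2\Delta\log(1+t\beta)$. This is the classical twofold Moutard transformation, see \cite{TT08}. On $\Sph^2$, it preserves $\int V$, $\ind V$ and $\nul V$, so it is a symmetry of the optimization problem.
\item At a local maximum the second variation is semidefinite, so each of its isotropic vectors lies in its kernel. If the associated harmonic map is ramified, we apply the infinitesimal transformation to a solution $f$ with a pole and a solution $h$ with a zero of higher order at the same point. This gives an isotropic vector that is too singular to lie in the kernel.
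\item Near the round metric, the transformation removes exactly the degenerate directions of the second variation. It then carries local maximality to all of $\mathcal V_m$.
\end{enumerate}

\section{Preliminaries}

\subsection{Eigenvalues and potentials}\label{sec:schur}

For $V>0$, the min-max principle shows that $\lambda_k(Vg_{\Sph^2})\ge1$ if and only if $\ind V\le k$. The eigenvalue is $C^0$-continuous in $V$. Hence, when $\lambda_k(Vg_{\Sph^2})=1$, the metric $Vg_{\Sph^2}$ is a local maximizer of $\overline\lambda_k$ in its conformal class if and only if $V$ is locally $k$-maximal, in either topology. Harmonic two-spheres are weakly conformal, and those defining $\mathcal V_m$ are immersions by Proposition~\ref{prop:CB}. Thus Theorem~\ref{thm:main} follows from Theorem~\ref{thm:pot} and uniformization.

Fix a smooth $V$. Write $L=L_V$ and $\K=\ker L$, and let $P$ be the orthogonal projection onto $\K^\perp$. For $v\in H^{-1}$, define a symmetric form on $\K$ by
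\[
B_v[u,u']=\int v\,uu'.
\]
For $v$ small in $L^\infty$, the operator $P(L-v)P$ is invertible on $\K^\perp$. Put
\begin{equation}\label{eq:schur}
R_v=\bigl(P(L-v)P\bigr)^{-1}P,\qquad
M(v)[u,u']=-B_v[u,u']-\langle vu,R_v(vu')\rangle .
\end{equation}
The form $M(v)$ is the Schur complement of $L-v$ on $\K$. It depends smoothly on $v\in L^\infty$, and
\begin{gather}
\ind(V+v)=\ind V+\ind M(v),\label{eq:ind}\\
\ker L_{V+v}=\{u+R_v(vu):u\in\ker M(v)\},\label{eq:ker}\\
\|R_v-R_0\|_{H^{-1}\to H^1}\le C\|v\|_\infty .\label{eq:res}
\end{gather}

\subsection{Products of solutions}

For solutions $f,h$ of $Lu=0$ on an open set, the form $*(f\,dh-h\,df)$ is closed. If the set is simply connected, let $\beta(f,h)$ denote a primitive. Define $\{f,h\}$ by $df\wedge dh=\{f,h\}\,dv_{g_{\Sph^2}}$. For any function $\varphi$, one has
\begin{equation}\label{eq:beta}
\Delta\beta(f,h)=2\{f,h\},\qquad
\langle d\varphi,d\beta(f,h)\rangle=h\{\varphi,f\}-f\{\varphi,h\}.
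\end{equation}

The first half of the next lemma is the transversality property of \cite{CdV88}. The proof follows Calabi's use of holomorphic differentials in \cite{Cal67}.

\begin{lemma}\label{lem:inj}
The linear maps
\[
S^2\K\to C^\infty(\Sph^2),\quad f\cdot h\mapsto fh,
\qquad
\Lambda^2\K\to C^\infty(\Sph^2),\quad f\wedge h\mapsto\Delta\beta(f,h),
\]
are injective.
\end{lemma}

\begin{proof}
View an element of either kernel as a function $G(z,w)$ that solves the equation in each variable. It vanishes on the diagonal together with its first derivatives. In the symmetric case this follows from $G(z,z)=0$. In the antisymmetric case it follows because the corresponding primitive is harmonic, hence constant.

Suppose that all derivatives of order less than $n$ vanish on the diagonal, where $n\ge2$. Work in a complex coordinate. By the equation, any derivative of order at most $n+1$ containing $\partial_z\bar\partial_z$ or $\partial_w\bar\partial_w$ vanishes on the diagonal. Differentiation along the diagonal shows that, in a derivative of order $n$, one can move all derivatives to the first variable at the cost of a sign. So every derivative of order $n$ is $0$, $\pm q$ or $\pm\bar q$, where $q(z)=\partial_z^nG(z,z)$. The differential $q\,dz^n$ is globally defined, and
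\[
\bar\partial q=\partial_z^n\bar\partial_wG(z,z)
=\partial\bigl[\partial_z^{n-1}\bar\partial_wG(z,z)\bigr]=0 .
\]
On the sphere, this forces $q=0$. By induction, $G(\cdot,w)$ vanishes to infinite order at $w$. Unique continuation gives $G=0$.
\end{proof}

Let $\K^2$ be the span of the products $uu'$ with $u,u'\in\K$. Let $\mathcal D$ be the space of smooth functions vanishing near a fixed finite set. It is dense in $H^{-1}$. Every linear functional on a finite-dimensional space of smooth functions is given by integration against an element of $\mathcal D$. So Lemma~\ref{lem:inj} implies that
\begin{equation}\label{eq:onto}
\text{every symmetric form on $\K$ equals $B_v$ for some $v\in\mathcal D$.}
\end{equation}
It also equals $B_w$ for a unique $w\in\K^2$.

\subsection{The Moutard transformation}

Fix solutions $f,h$ on a simply connected domain and put $\beta=\beta(f,h)$. For a third solution $u$, set
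\[
Su=f\,\beta(h,u)-h\,\beta(f,u).
\]
For any choice of the primitives, \eqref{eq:beta} gives
\begin{equation}\label{eq:S}
L(Su)=vu,\qquad\text{where }\ v=-2\Delta\beta=-4\{f,h\}.
\end{equation}
In particular, $L(\beta f)=-vf$ and $L(\beta h)=-vh$. We also have
\begin{equation}\label{eq:dS}
d(Su)=\beta(h,u)\,df-\beta(f,u)\,dh-u\,d\beta .
\end{equation}

\begin{proposition}\label{prop:moutard}
Let $f,h\in\K$, and suppose that $\tau=1+t\beta$ is positive on $\Sph^2$. Put $V_t=V-2\Delta\log\tau$. Then
\[
u_t=u+\frac{t\,Su}{\tau}\in\ker L_{V_t}\qquad\text{for all }u\in\K .
\]
Moreover, $\int V_t=\int V$, $\nul V_t=\nul V$ and $\ind V_t=\ind V$.
\end{proposition}

\begin{proof}
For any function $w$,
\[
\tau^2L_{V_t}(w/\tau)=\tau Lw+2\langle dw,d\tau\rangle+w\Delta\tau .
\]
For $w=\tau u$, the right-hand side is $2u(\tau\Delta\tau+|d\tau|^2)$. For $w=tSu$, it is the opposite quantity. This follows from \eqref{eq:S}, \eqref{eq:dS} and the identity $2\langle df,d\beta\rangle+f\Delta\beta=0$, which holds for $h$ as well. Hence $L_{V_t}u_t=0$.

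Normalize $\beta(f,u)$ and $\beta(h,u)$ to vanish at a point $x_0$. If $u\neq0$ vanishes there to order $j\ge0$, then $Su$ vanishes to order at least $j+1$ by \eqref{eq:dS}. So $u\mapsto u_t$ is injective, and $\nul V_t\ge\nul V$.

The pair $f/\tau,\,h/\tau\in\ker L_{V_t}$ has primitive $\beta/\tau$, and $1-t\beta/\tau=1/\tau$. Thus $V$ is a transform of $V_t$, and the nullities are equal. The same holds for every parameter between $0$ and $t$, so no eigenvalue crosses zero and the index is constant. The equality of the integrals is clear.
\end{proof}

\begin{remark}\label{rem:cont}
The transformation extends continuously to nearby potentials of the same nullity. Let $v$ be smooth and small in $C^0$, with $\nul(V+v)=\nul V$. By \eqref{eq:ker} and elliptic estimates, the functions $f+R_v(vf)$ and $h+R_v(vh)$ lie in $\ker L_{V+v}$ and depend continuously on $v$ in $C^1$. Normalize their primitive to agree with $\beta$ at a fixed point. By \eqref{eq:beta}, the resulting transform $(V+v)_t$ depends continuously on $(v,t)$ in $C^0$.
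\end{remark}

\subsection{Harmonic two-spheres}

We extend the dot product of $\R^{n+1}$ complex bilinearly.

\begin{proposition}[\cite{Cal67,Bar75}]\label{prop:CB}
Let $\Phi\colon\Sph^2\to\Sph^n$ be a nonconstant linearly full harmonic map. Then $n=2m$, and the following hold.
\begin{enumerate}
\item $\partial^i\Phi\cdot\partial^j\Phi=0$ whenever $i+j\ge1$.
\item $\int|d\Phi|^2\ge4\pi m(m+1)$, with equality if and only if $\partial\Phi,\dots,\partial^m\Phi$ are linearly independent at every point.
\item In the case of equality, let $W=\operatorname{span}_{\C}(\partial\Phi,\dots,\partial^m\Phi)$. Then $\C^{2m+1}=W\oplus\C\Phi\oplus\overline W$ and $\partial W\subset W$. The group $SO(2m+1,\C)$ acts transitively on the pairs $\pm\Phi$ of such maps by $W\mapsto AW$.
\end{enumerate}
\end{proposition}

Item (2) is the Pl\"ucker formula: the excess equals $4\pi$ times the number of zeros of $\partial\Phi\wedge\dots\wedge\partial^m\Phi$.

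\begin{lemma}\label{lem:orbit}
Every $V\in\mathcal V_m$ is obtained from the constant potential $m(m+1)$ by finitely many Moutard transformations within $\mathcal V_m$. In particular, $\ind V=m^2$ and $\nul V=2m+1$.
\end{lemma}

\begin{proof}
Let $\Phi$ and $W$ be as in Proposition~\ref{prop:CB}(3). Let $I$ be the real skew-symmetric matrix function that equals $-i$ on $W$, $0$ on $\Phi$ and $i$ on $\overline W$. Since $\partial W\subset W$ and $\partial\overline W\subset\overline W\oplus\C\Phi$, we find
\[
\partial I=-i\,(\Phi\,\partial\Phi^T-\partial\Phi\,\Phi^T).
\]
As $*dz=-i\,dz$, we may take $\beta(\Phi^j,\Phi^l)=I^{jl}$.

Apply Proposition~\ref{prop:moutard} with $f=\Phi^1$, $h=\Phi^2$ and $|t|<1$. Let $Ex=x^1e_2-x^2e_1$. Then $S\Phi=I^TE\Phi$. This vector is orthogonal to $\Phi$, has length $|E\Phi|$, and its first two components are $-\beta f$ and $-\beta h$. Therefore
\[
E\Phi_t=E\Phi/\tau,\qquad |\Phi_t|^2=1+t^2|E\Phi_t|^2,\qquad
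\Phi_t\cdot(1-itE)w=0\quad(w\in W).
\]
Multiply the first two components of $\Phi_t$ by $\sqrt{1-t^2}$. We get a unit vector $\Psi$ with $L_{V_t}\Psi=0$, so $V_t=|d\Psi|^2$. It is orthogonal to $\exp(-isE)W$, where $t=\tanh s$. Thus the Moutard transformation realizes the action of $\exp(-isE)$.

These matrices, together with the real rotations, generate $SO(2m+1,\C)$. Real rotations do not change the density, and the Veronese map has density $m(m+1)$.
\end{proof}

\section{Proof of necessity}

In this section, $V$ is locally $k$-maximal for the $C^\infty$ topology, with $k\ge1$. All competitors belong to $V+\mathcal D$.

\subsection{Optimality conditions}

The first-order argument is standard; compare \cite{Nad96,ESI08}.

\begin{lemma}\label{lem:first}
There is a nonconstant linearly full harmonic map $\Phi\colon\Sph^2\to\Sph^n$ with $V=|d\Phi|^2$. Moreover, $\ind V=k$.
\end{lemma}

\begin{proof}
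The sums of squares of elements of $\K$ form a closed convex cone in $\K^2$. Suppose that it does not contain the constant $1$. Separate $1$ from the cone by a linear functional on $\R+\K^2$, and subtract a small multiple of the integral. This gives $v\in\mathcal D$ with $\int v>0$ and $B_v<0$. For small $t>0$, we have $M(tv)>0$. So $V+tv$ has the same index and a larger integral, a contradiction.

Hence $1=\sum(\Phi^i)^2$ for some linearly independent $\Phi^i\in\K$. Then $\Phi$ is harmonic and $V=|d\Phi|^2$. For every $v$,
\begin{equation}\label{eq:trace}
\int v=\sum_iB_v[\Phi^i,\Phi^i].
\end{equation}

By \eqref{eq:onto}, we can choose $v\in\mathcal D$ so that $B_v$ is nondegenerate, has exactly one positive direction, and makes \eqref{eq:trace} positive. Then $\ind(V+tv)=\ind V+1$ for small $t>0$. Maximality forces $\ind V=k$. In particular, $V\not\equiv0$.
\end{proof}

Let $\K_\Phi\subset\K$ be the span of the components of $\Phi$. Let $\K_\Phi\K\subset\K^2$ be the span of the products $\Phi^iu$ with $u\in\K$. We use the second variation only through the following statement.

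\begin{proposition}\label{prop:second}
Suppose that $v\in H^{-1}(\Sph^2)$ and $X\in H^1(\Sph^2,\R^{n+1})$ satisfy
\[
B_v=0,\qquad LX=v\Phi,\qquad\int v\,(X\cdot\Phi)=0 .
\]
Then $X\cdot\Phi\in\K_\Phi\K$. In particular, $X\cdot\Phi$ is smooth.
\end{proposition}

\begin{proof}
Let $\mathcal Z\subset H^{-1}$ be the annihilator of $\K_\Phi\K$, and put
\[
\mathcal Z^-=\{y\in\mathcal Z:B_y\le0\},\qquad H(y)=\langle y\Phi,R_0(y\Phi)\rangle .
\]
We first show that $H\ge0$ on $\mathcal Z^-$. By density and \eqref{eq:onto}, any $y$ is an $H^{-1}$-limit of elements of $\mathcal D$ with the same form $B_y$. So we may assume that $y\in\mathcal D$. Note that $\int y=0$.

For $\varepsilon>0$, choose $w\in\mathcal D$ with
\[
B_w[u,u]=-\langle yu,R_0(yu)\rangle-\varepsilon\|u\|_{L^2}^2\qquad(u\in\K).
\]
Then $M(ty+t^2w)=-tB_y+\varepsilon t^2\,\mathrm{Id}+O(t^3)$ is positive definite for small $t>0$. Maximality and \eqref{eq:trace} give
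\[
0\ge\int w=-H(y)-4\pi\varepsilon .
\]
Letting $\varepsilon\to0$, we get $H(y)\ge0$.

The components of $X-R_0(v\Phi)$ lie in $\K$, so $H(v)=0$. For $y\in\mathcal Z^-$ and every $s\in\R$, we have $y+sv\in\mathcal Z^-$. Hence
\[
0\le H(y+sv)=H(y)+2s\int y\,(X\cdot\Phi).
\]
It follows that $X\cdot\Phi$ is annihilated by $\mathcal Z^-$. This cone spans $\mathcal Z$, since by \eqref{eq:onto} it contains an element whose form is negative definite on $\K/\K_\Phi$. Thus $X\cdot\Phi\in\K_\Phi\K$.
\end{proof}

We take $X=S\Phi$. For a solution $f$ on a simply connected domain, put
\[
Y_f=\beta(f,\Phi),\qquad Jf=Y_f\cdot\Phi,
\]
where $\beta$ is applied componentwise. By \eqref{eq:beta} and $\Phi\cdot d\Phi=0$, the function $Jf$ is again a solution. For $n=2$, this is the passage to the support function of the conjugate minimal surface; compare \cite{MR91,EK93}. With this notation,
\begin{equation}\label{eq:sigma}
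S\Phi=fY_h-hY_f,\qquad S\Phi\cdot\Phi=f\,Jh-h\,Jf .
\end{equation}

\subsection{Absence of extra eigenfunctions}

\begin{lemma}\label{lem:extra}
$\K=\K_\Phi$.
\end{lemma}

\begin{proof}
Suppose that $f\in\K\setminus\K_\Phi$, and take $h=Jf\in\K$. Let $v$ be as in \eqref{eq:S}. For $u,u'\in\K$, we have $B_v[u,u']=\int u'L(Su)=0$. Since $S\Phi\cdot\Phi\in\K^2$, Proposition~\ref{prop:second} applies and gives
\[
f\,Jh-h^2\in\K_\Phi\K .
\]
By Lemma~\ref{lem:inj}, this says that $[f]\,[Jh]=[h]^2$ in the symmetric algebra of $\K/\K_\Phi$. By unique factorization, $[h]=c[f]$ for some $c\in\R$. After adding a constant vector to $Y_f$, we may assume that $Jf=cf$.

Write $Y_f=cf\,\Phi+s$ with $s\perp\Phi$, and let $\nabla$ be the induced connection on $\Phi^\perp$. The equation $\partial Y_f=-i(f\,\partial\Phi-\Phi\,\partial f)$ becomes
\[
s\cdot\partial\Phi=(c-i)\,\partial f,\qquad\nabla_zs=-(c+i)f\,\partial\Phi .
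\]
Put $F=\sqrt{1+c^2}\,f$ and $\zeta=(c+i)/\sqrt{1+c^2}$. Then
\begin{equation}\label{eq:assoc}
\partial F=\zeta\,s\cdot\partial\Phi,\qquad\nabla_zs=-\zeta F\,\partial\Phi .
\end{equation}
These equations and their conjugates say that $F\Phi+s$ is parallel for a metric connection on $\Sph^2\times\R^{n+1}$. Since $\Phi$ is harmonic and $|\zeta|=1$, this connection is flat; it is a member of the associated family of $\Phi$ \cite{Poh76,Uhl89}.

Choose a parallel orthonormal frame $\Psi^i\Phi+s^i$ with $s^i\perp\Phi$. Then $\sum(\Psi^i)^2=1$, and \eqref{eq:assoc} gives $L\Psi^i=0$. By Lemma~\ref{lem:inj},
\[
\sum\Psi^i\otimes\Psi^i=\sum\Phi^i\otimes\Phi^i,
\]
so every $\Psi^i$ lies in $\K_\Phi$. But $F$ is a linear combination of the $\Psi^i$, which contradicts the choice of $f$.
\end{proof}

\subsection{Absence of ramification}

By Proposition~\ref{prop:CB} and Lemma~\ref{lem:extra}, we have $n=2m$ and $\dim\K=2m+1$.

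\begin{lemma}\label{lem:ram}
At every point, the map
\[
\K\to\R\oplus\C^m,\qquad u\mapsto(u,\partial u,\dots,\partial^mu),
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Suppose that this fails at a point $x$. Take a complex coordinate $z$ centered at $x$, and put $r=|z|$. The two spaces have the same real dimension, so the map has both a kernel and a cokernel.

\textbf{A zero and a pole.} Let $h\ne0$ be in the kernel. By the equation, all its derivatives of order at most $m$ vanish at $x$. Hence
\[
h=\re(\kappa z^b)+O(r^{b+1}),\qquad\kappa\ne0,\quad b>m .
\]
The cokernel gives a nonzero distribution $\ell[u]=\re\sum_{j\le a}c_j\partial^ju(0)$, of exact order $a\le m$, that vanishes on $\K$. Since $\Phi(x)\ne0$, we have $a\ge1$. By the Fredholm alternative, there is a distribution $f$ with $Lf=\ell$, smooth away from $x$. A fundamental solution of $L$ has the form $A(z,w)\log|z-w|$ plus a smooth function, where $A$ is smooth and nonzero on the diagonal. Differentiating it in $w$, we get
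\[
f=\re(\alpha z^{-a})+O(r^{-a+1/2}),\qquad\alpha\ne0 .
\]
Both expansions may be differentiated.

\textbf{The variation.} The domain $\Sph^2\setminus\{x\}$ is simply connected, so $Y_f$ and $\beta=\beta(f,h)$ are defined on it. Since $d\beta=O(r^{b-a-1})$ and $b-a\ge1$, we may normalize $\beta$ so that $\beta=O(r^{b-a})$. Normalize $Y_h$ by $Y_h(x)=0$. Integrating the defining equations gives
\begin{equation}\label{eq:Y}
\begin{aligned}
Y_f&=-\Phi(x)\im(\alpha z^{-a})+O(r^{-a+1/2}),\\
Y_h&=-\Phi(x)\im(\kappa z^b)+O(r^{b+1}).
\end{aligned}
\end{equation}
Put $X=fY_h-hY_f$ and $v=-4\{f,h\}$. Then $dX=O(r^{b-a-1})$, so $X$ is Lipschitz on $\Sph^2$. Also $v=O(r^{-1})$, so $v\in L^{3/2}\subset H^{-1}$. Therefore the equation $LX=v\Phi$ of \eqref{eq:S} holds weakly across $x$. Testing it against $\K$ and using $\K=\K_\Phi$, we obtain $B_v=0$.

Away from $x$, formulas \eqref{eq:S} and \eqref{eq:sigma} give
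\[
v\,(X\cdot\Phi)=Jf\;L(\beta h)-Jh\;L(\beta f).
\]
Apply Green's formula on the complement of the disk $\{r<\varepsilon\}$. Since $Jf$ and $Jh$ are solutions, only boundary terms remain. We have
\[
Jf=O(r^{-a}),\quad\beta h=O(r^{2b-a}),\quad Jh=O(r^b),\quad\beta f=O(r^{b-2a}),
\]
with the corresponding bounds on the gradients. So the boundary terms are $O(\varepsilon^{2(b-a)})$, and $\int v\,(X\cdot\Phi)=0$.

\textbf{The contradiction.} By Proposition~\ref{prop:second}, the function $X\cdot\Phi$ is smooth. On the other hand, \eqref{eq:sigma} and \eqref{eq:Y} show that
\[
X\cdot\Phi=\im\bigl(\alpha\bar\kappa\,z^{-a}\bar z^{\,b}\bigr)+o(r^{b-a}).
\]
The leading term is homogeneous of degree $b-a$ and has angular frequency $a+b>b-a$. It is not a polynomial, which contradicts Taylor's formula.
\end{proof}

Lemma~\ref{lem:ram} implies that $\partial\Phi,\dots,\partial^m\Phi$ are everywhere linearly independent. So $V\in\mathcal V_m$ by Proposition~\ref{prop:CB}. Lemmas~\ref{lem:first} and~\ref{lem:orbit} give $k=\ind V=m^2$. This proves the first part of Theorem~\ref{thm:pot}.

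\section{Proof of sufficiency}

Let $V=|d\Phi|^2\in\mathcal V_m$. By Lemma~\ref{lem:orbit}, $\ind V=m^2$ and the components of $\Phi$ form a basis of $\K$. Consider the following property:
\begin{equation}\label{eq:P}
\int v\le0\quad\text{for all smooth $C^0$-small $v$ with }\nul(V+v)=2m+1 .
\end{equation}

\subsection{Reduction to potentials of full nullity}

\begin{lemma}\label{lem:red}
If $V$ satisfies \eqref{eq:P}, it is locally $m^2$-maximal for the $C^0$ topology.
\end{lemma}

\begin{proof}
Let $v$ be smooth and $C^0$-small, with $\ind(V+v)\le m^2$. Then $M(v)\ge0$ by \eqref{eq:ind}. The derivative of $M$ at zero is $w\mapsto-B_w$, which maps $\K^2$ isomorphically onto the symmetric forms on $\K$. By the implicit function theorem, there is $w\in\K^2$ with
\[
M(v+w)=0,\qquad B_w=M(v)+o(\|M(v)\|)\quad\text{as }\|v\|_\infty\to0 .
\]
Since $M(v)\ge0$ and the $\Phi^i$ form a basis, \eqref{eq:trace} gives
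\[
\int w=\sum_iM(v)[\Phi^i,\Phi^i]+o(\|M(v)\|)\ge0 .
\]
By \eqref{eq:ker}, $\nul(V+v+w)=2m+1$. Hence $\int v\le\int(v+w)\le0$.
\end{proof}

\subsection{The round metric}

\begin{lemma}\label{lem:round}
The constant potential $V=m(m+1)$ satisfies \eqref{eq:P}.
\end{lemma}

\begin{proof}
Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$, so that $\K=\mathcal H_m$. Let $\mathcal T$ be the span of the functions $\Delta\beta(f,h)$ with $f,h\in\K$. The maps of Lemma~\ref{lem:inj} are injective and $SO(3)$-equivariant. So the Clebsch--Gordan formula gives
\[
\K^2=\mathcal H_0\oplus\mathcal H_2\oplus\dots\oplus\mathcal H_{2m},\qquad
\mathcal T=\mathcal H_1\oplus\mathcal H_3\oplus\dots\oplus\mathcal H_{2m-1}.
\]

Let $v$ be as in \eqref{eq:P}. We first reduce to the case $v\perp\mathcal T$. Choose a basis $f_l\wedge h_l$, $1\le l\le N$, of $\Lambda^2\K$. For small $t\in\R^N$, apply to $V+v$ in succession the $N$ transformations of Remark~\ref{rem:cont} with these pairs and with parameters $t_l$. The result $V+v(t)$ has the same integral and nullity as $V+v$, and depends continuously on $(v,t)$.

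For $v=0$, the projection of $v(t)$ to $\mathcal T$ is a smooth function of $t$. Its partial derivatives at the origin are $-2\Delta\beta(f_l,h_l)$, so it is a local diffeomorphism. By the stability of the Brouwer degree, for small $v$ this projection vanishes at some $t$, which tends to zero with $\|v\|_\infty$. Replacing $v$ by $v(t)$, we may assume that $v\perp\mathcal T$.

Now write $v=v'+v''$, where $v'\in\K^2$ and $v''$ contains only harmonics of degree greater than $2m$. Since $M(v)=0$, formula \eqref{eq:schur} gives $\|B_v\|\le C\|v\|_{H^{-1}}^2$. Hence $\|v'\|_\infty\le C\|v\|_{H^{-1}}^2$.

The components of $v''\Phi$ are orthogonal to all harmonics of degree at most $m$. They therefore lie in the positive spectral subspace of $L$, and
\[
\langle v''\Phi,R_0(v''\Phi)\rangle\ge c_1\|v''\Phi\|_{H^{-1}}^2\ge c_2\|v''\|_{H^{-1}}^2 .
\]
The last step uses $v''=(v''\Phi)\cdot\Phi$. Take the trace of $M(v)=0$ in the basis $\Phi^i$ and apply \eqref{eq:res}. We obtain
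\[
\int v=-\langle v\Phi,R_v(v\Phi)\rangle\le-\bigl(c_2-C\|v\|_\infty\bigr)\|v\|_{H^{-1}}^2\le0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pot} and Theorem~\ref{thm:main}}

By Proposition~\ref{prop:moutard} and Remark~\ref{rem:cont}, a Moutard transformation $V\mapsto V_t$ sends the potentials of nullity $2m+1$ near $V$ to potentials of the same nullity and integral near $V_t$. Hence \eqref{eq:P} for $V_t$ implies \eqref{eq:P} for $V$. The transformation is reversible, so the converse holds too.

By Lemmas~\ref{lem:round} and~\ref{lem:orbit}, every $V\in\mathcal V_m$ satisfies \eqref{eq:P}. Lemma~\ref{lem:red} then proves the second part of Theorem~\ref{thm:pot}. Theorem~\ref{thm:main} follows as explained in Section~\ref{sec:schur}. \qed

\end{document}
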